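\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}{Lemma}[section]
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Def}{Definition}[section]
\newtheorem{Rmk}{Remark}[section]
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prb}{\mathbb{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}

\title{A Positive Lyapunov Exponent for the Stochastic\\ Navier--Stokes Equations on the $\beta$-Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the two dimensional Navier--Stokes equations on a periodic $\beta$-plane, driven by an additive white noise, are chaotic when the viscosity is small and $\beta$ is large: the top Lyapunov exponent of the unique invariant measure is strictly positive. The result concerns the full partial differential equation, with the usual viscosity and without truncation. It holds on a dense set of flat tori, for every sufficiently regular homogeneous noise whose spectrum is bounded below by a power law. The growth is produced by a resonant triad of Rossby waves. The main step is an anti-concentration estimate, which shows that an arbitrary tangent vector shares in this growth at a logarithmic cost. The equations govern the barotropic solutions of the stochastic primitive equations of the ocean.
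\end{abstract}

\section{Introduction}

This paper concerns the sensitivity to initial data of the stochastic barotropic vorticity equation
\begin{equation}\label{eq:main}
 d\omega+(u\cdot\nabla\omega+\beta u_2-\nu\Delta\omega)\,dt=\sigma\,dW,
 \qquad u=\nabla^\perp\Delta^{-1}\omega,
\end{equation}
on a flat two dimensional torus. These are the Navier--Stokes equations in the $\beta$-plane approximation, a basic model of geophysical turbulence \cite{Rh}. We show that, in a suitable range of parameters, two infinitesimally close solutions driven by the same noise separate at an exponential rate.

Noise is put into models of the ocean and the atmosphere largely to account for their limited predictability, which is attributed to the growth of small errors \cite{Lor}. The mathematical study of these models began with their well-posedness. Debussche, Glatt-Holtz and Temam \cite{DGT} constructed local solutions for an abstract class of stochastic fluid equations, whose main examples are the primitive equations on the $\beta$-plane and the Navier--Stokes equations. For the primitive equations this was followed by global existence \cite{DGTZ}, by the existence of invariant measures \cite{GKVZ}, and recently by exponential mixing \cite{LLL}. For the two dimensional Navier--Stokes equations the corresponding theory is well established \cite{HM,KS}. These results describe the law of a solution. They do not say whether errors grow, that is, whether the top Lyapunov exponent $\lambda_1$ is positive.

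At large viscosity $\lambda_1$ is negative and solutions synchronize \cite{Mat}. Its positivity at small viscosity, often called Eulerian chaos, is a well known problem; see the survey \cite{ICM}. Bedrossian, Blumenthal and Punshon-Smith \cite{BBP} proved it for a class of weakly damped systems in finite dimensions, and Bedrossian and Punshon-Smith \cite{BP} for the Galerkin truncations of the Navier--Stokes equations. Their method involves the dimension of the phase space and the sum of all the exponents, and both are infinite for the partial differential equation. The Lagrangian chaos established in \cite{Lag} concerns fluid particles and not the velocity field. For the untruncated Navier--Stokes equations Hairer, Punshon-Smith, Rosati and Yoo \cite{HPRY}, following \cite{HR}, obtained a lower bound for $\lambda_1$ which is finite but negative. To the best of our knowledge, Theorem~\ref{thm:main} below is the first proof that $\lambda_1>0$ for an untruncated Navier--Stokes system with a non-degenerate additive white noise.

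The mechanism is as follows. When $\beta$ is large, Fourier modes exchange energy mainly through resonant triads of Rossby waves \cite{LG}. For the randomly forced equation this limit was justified by Kuksin and Maiocchi \cite{KM}. On the tori that we consider, the limit system splits into independent finite dimensional blocks, and the theorem of \cite{BBP} shows that one of them is chaotic.

The difficulty is to return to a finite $\beta$. Lyapunov exponents need not be lower semicontinuous at a reducible cocycle, even for products of random matrices \cite{Kif}. In our case a rare event can turn the tangent vector away from the chaotic block. It could then remain in a contracting subspace, or move to ever higher frequencies and decay faster than any exponential. We exclude both possibilities with one argument. We construct many perturbed copies of the noise, each having almost the original law. The perturbations are chosen so that the \emph{difference} of any two of the resulting tangent vectors points towards the chaotic block. These differences grow, so at most one copy of the tangent vector can stay small. Since all the copies have almost the same law, the original vector stays small only with small probability.

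The idea that a non-degenerate noise returns tangent vectors to low frequencies is due to \cite{HR,HPRY}, where it is implemented differently. To build the copies we use a feedback on low modes together with Girsanov's theorem. This device goes back to \cite{FP} and is standard in proofs of unique ergodicity \cite{GMR,KS}.

Section~\ref{sec:frame} fixes the setting and states the main result. Section~\ref{sec:res} studies the resonant system. Section~\ref{sec:anti} contains the anti-concentration estimate, and Section~\ref{sec:pos} proves the theorem. In Section~\ref{sec:ex} we construct the tori to which it applies and recall the relation with the primitive equations. The averaging argument for large $\beta$ is deferred to Section~\ref{sec:limit}, and some standard moment bounds to Section~\ref{sec:app}.

\section{Mathematical Framework}\label{sec:frame}

\subsection{Spaces and Operators}

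Let $\Gamma\subset\mathbb{R}^2$ be the lattice of wave vectors of the torus. We work with real functions of mean zero, $f=\sum_{k\in\Gamma\setminus\{0\}}f_ke^{ik\cdot x}$ with $f_{-k}=\bar f_k$. The norm of $H^j$ is given by $\|f\|_j^2=\sum|k|^{2j}|f_k|^2$, and $\langle\cdot,\cdot\rangle$ is the inner product of $H^0$. We set $A=-\Delta$ and
\[
 (\Theta f)_k=i\theta_kf_k,\qquad \theta_k=\frac{k_1}{|k|^2}.
\]
The operator $\Theta$ commutes with $A$, and it is bounded and skew-adjoint on every $H^j$. Equation \eqref{eq:main} reads
\begin{equation}\label{eq:abs}
 d\omega=\big(-\nu A\omega+\beta\Theta\omega+B(\omega,\omega)\big)dt+\sigma\,dW,
\end{equation}
where $B$ is the symmetric bilinear map
\[
 B(f,g)_k=\sum_{p+q=k}b(p,q)f_pg_q,\qquad
 b(p,q)=\frac{p\times q}{2}\Big(\frac1{|q|^2}-\frac1{|p|^2}\Big).
\]
Throughout, the constants $C,c>0$ may depend on $\Gamma$, $\sigma$ and $\nu$, but never on $\beta$.

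\subsection{The Nonlinear Term}

If $k=p+q$ then $|p\times q|\le|k|\min(|p|,|q|)$ and $\big||p|^2-|q|^2\big|\le2|k|\max(|p|,|q|)$. Hence
\begin{equation}\label{eq:b}
 |b(p,q)|\le\frac{|k|^2}{|p||q|}\le\frac{2|k|}{\min(|p|,|q|)}.
\end{equation}
Young's inequality for convolutions now gives
\begin{gather}
 \|B(f,g)\|_{j-1}\le C\|f\|_{12}\|g\|_j\quad(-4\le j\le1),\qquad
 \|B(f,f)\|_{11}\le C\|f\|_{1/2}\|f\|_{12},\label{eq:B1}\\
 \|B(f,g)\|_{-4}\le C\|f\|_{-1}\|g\|_{-1},\qquad
 \|B(f,g)\|_{-2}\le C\|f\|_0\|g\|_0.\label{eq:B2}
\end{gather}
For the last of these, note that the $\ell^{4/3}$ norm of $(f_p/|p|)$ is at most $C\|f\|_0$. Writing $u_f=\nabla^\perp\Delta^{-1}f$, we have $2B(f,g)=-u_f\cdot\nabla g-u_g\cdot\nabla f$ and $\|u_g\|_{L^\infty}\le C\|g\|_1$. An integration by parts therefore yields
\begin{equation}\label{eq:B3}
 \langle B(f,f),f\rangle=0,\qquad|\langle B(f,g),g\rangle|\le C\|f\|_0\|g\|_1^2.
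\end{equation}

\subsection{The Stochastic Framework}

Fix a stochastic basis $(\Omega,\cF,\{\cF_t\}_{t\ge0},\Prb)$ carrying standard complex Brownian motions $W_k$, which are independent except that $W_{-k}=\bar W_k$. The noise is $\sigma W=\sum\sigma_kW_ke^{ik\cdot x}$. We assume that, for some $s\ge14$,
\begin{equation}\label{eq:noise}
 \sigma_{-k}=\sigma_k,\qquad c|k|^{-s}\le\sigma_k\le C|k|^{-14}.
\end{equation}
Equation \eqref{eq:abs} is then globally well posed in $H^0$ and has a unique invariant measure. The proofs for $\beta=0$ (see \cite{KS,GMR}) apply, since $\Theta$ drops out of the energy estimates for solutions and for their differences. From now on $\omega$ is the stationary solution, and
\[
 R(t)=1+\|\omega(t)\|_{12},\qquad\tilde\omega(t)=e^{-\beta t\Theta}\omega(t).
\]
By stationarity, every statement below that starts at time $0$ may also be applied starting from any other deterministic time. The following bounds are uniform in $\beta$; see Section~\ref{sec:app}.

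\begin{Lem}\label{lem:mom}
There is a constant $C_0$ such that, for all $r\ge2$ and $T\ge1$,
\begin{gather}
 \E\sup_{[0,1]}R^r+\E\|\tilde\omega\|^r_{C^{1/3}([0,1];H^{10})}\le C(r),\label{eq:mom1}\\
 \E\sup_{0\le t'\le t\le T}\Big(\int_{t'}^tR^2-C_0(t-t')\Big)_+^r\le C(r)\,T^{r/2}.\label{eq:mom2}
\end{gather}
\end{Lem}

Let $J_{t',t}$ be the solution operator of the linearized equation
\begin{equation}\label{eq:lin}
 \partial_tv=-\nu Av+\beta\Theta v+2B(\omega,v).
\end{equation}
Energy estimates based on \eqref{eq:B1} give
\begin{equation}\label{eq:J}
 \|J_{t',t}\|_{H^j\to H^j}\le\exp\Big(C\int_{t'}^tR^2\Big),\qquad-4\le j\le1.
\end{equation}
We also use the Dirichlet quotient $Q(v)=\|v\|_1^2/\|v\|_0^2$. As in \cite{BT}, along a solution of \eqref{eq:lin} we have
\[
 \tfrac12\|v\|_0^2\,\frac{dQ}{dt}=-\nu\|(A-Q)v\|_0^2+2\langle B(\omega,v),(A-Q)v\rangle.
\]
Since $\|B(\omega,v)\|_0\le CR\|v\|_1$, it follows that
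\begin{equation}\label{eq:Q}
 \frac{dQ}{dt}\le CR^2Q,\qquad
 -2\nu Q-CR^2\le\frac d{dt}\log\|v\|_0\le-\frac\nu2Q+CR^2.
\end{equation}
In particular, a solution with non-zero data in $H^1$ never vanishes, and its quotient is locally bounded in time.

\subsection{Definitions and the Main Result}

\begin{Def}
The \emph{top Lyapunov exponent} of \eqref{eq:main} is
\[
 \lambda_1(\nu,\beta)=\lim_{t\to\infty}\frac1t\,\E\log\|J_{0,t}\|_{H^0\to H^0}.
\]
\end{Def}
By \eqref{eq:mom1}, \eqref{eq:J} and the subadditive ergodic theorem, this limit exists in $[-\infty,\infty)$ and is also the almost sure limit of $t^{-1}\log\|J_{0,t}\|_{H^0\to H^0}$.

\begin{Def}\label{def:res}
A \emph{triad} is a set $\{a_1,a_2,a_3\}\subset\Gamma$ of non-collinear vectors with sum zero. It is \emph{resonant} if $\theta_{a_1}+\theta_{a_2}+\theta_{a_3}=0$. The lattice $\Gamma$ is \emph{simply resonant} if
\begin{itemize}
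\item[(i)] $\theta_k\ne0$ for every $k\in\Gamma\setminus\{0\}$, and
\item[(ii)] the resonant triads are exactly the non-zero integer multiples of one triad $\{a_1,a_2,a_3\}$, whose vectors have three different lengths.
\end{itemize}
\end{Def}

Almost every lattice becomes simply resonant after a suitable rotation, and simply resonant lattices are dense; see Proposition~\ref{prop:lat}.

\begin{Thm}\label{thm:main}
Let $\Gamma$ be simply resonant and let $\sigma$ satisfy \eqref{eq:noise}. There exist $\nu_0>0$ and a function $\lambda_\triangle:(0,\nu_0)\to(0,\infty)$, with $\lambda_\triangle(\nu)/\nu\to\infty$ as $\nu\to0$, such that the following holds. For every $\nu\in(0,\nu_0)$ and every $\lambda\in(0,\lambda_\triangle(\nu))$ there is a $\beta_0$ such that, for all $\beta\ge\beta_0$,
\begin{itemize}
\item[(i)] $\lambda_1(\nu,\beta)\ge\lambda>0$;
\item[(ii)] $\displaystyle\liminf_{t\to\infty}t^{-1}\E\log\|J_{0,t}v_0\|_0\ge\lambda$ for every non-zero $v_0\in H^1$.
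\end{itemize}
\end{Thm}

\begin{Rmk}
\mbox{}
\begin{itemize}
\item[(i)] The noise is fixed before $\nu$ and $\beta$ are chosen. It need not favor the resonant modes, and there is no deterministic force.
\item[(ii)] Our method needs $\beta$ to be large. It does not settle the case $\beta=0$.
\item[(iii)] The resonance need not be exact. One may add a term $\beta'u_1$ with $|\beta'|\le1/\beta$ to \eqref{eq:main}. This term is skew-adjoint and commutes with $A$, so its only effect on the proof is a further error, with a factor $1/\beta$, in \eqref{eq:block}. Thus on almost every flat torus the conclusion holds for an unbounded open set of planetary vorticity gradients.
\end{itemize}
\end{Rmk}

\subsection{A Tool From Finite Dimensional Dynamics}

We shall use the following result of Bedrossian, Blumenthal and Punshon-Smith \cite[Theorem C]{BBP}.

\begin{Prop}\label{prop:BBP}
Let $\cN$ be a non-zero homogeneous quadratic vector field on $\mathbb{R}^d$ with $z\cdot\cN(z)=0$ and $\operatorname{div}\cN=0$. Let $A$ be a symmetric positive definite matrix and let $X_i\in\mathbb{R}^d$. For $\epsilon\in(0,1]$ consider
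\[
 dz=(\cN(z)-\epsilon Az)\,dt+\sqrt\epsilon\sum_iX_i\,dW_i,\qquad\dot y=(D\cN(z)-\epsilon A)y,
\]
with independent real Brownian motions $W_i$. Assume that the process $(z,y/|y|)$ on $\mathbb{R}^d\times S^{d-1}$ satisfies the parabolic H\"ormander condition, uniformly in $\epsilon$ on bounded sets, and has a unique stationary measure for each $\epsilon$. Then the top Lyapunov exponent $\lambda(\epsilon)$ satisfies $\lambda(\epsilon)/\epsilon\to\infty$ as $\epsilon\to0$.
\end{Prop}

\section{The Resonant System}\label{sec:res}

In the rotating variables, \eqref{eq:abs} becomes
\begin{equation}\label{eq:rot}
 d\tilde\omega_k=\Big(-\nu|k|^2\tilde\omega_k+\sum_{p+q=k}b(p,q)\,e^{i\beta(\theta_p+\theta_q-\theta_k)t}\,\tilde\omega_p\tilde\omega_q\Big)dt+\sigma_k\,d\tilde W_k.
\end{equation}
Here $d\tilde W_k=e^{-i\beta\theta_kt}dW_k$, so $\tilde W$ is again a family of $\cF_t$-Brownian motions with the law of $W$. The \emph{resonant system} is obtained by keeping only the terms with $\theta_p+\theta_q=\theta_k$. Since $b$ vanishes on collinear pairs, Definition~\ref{def:res} shows that it couples only modes lying in the same set
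\[
 \cT_n=\{\pm na_1,\pm na_2,\pm na_3\},\qquad n\ge1.
\]
These sets are pairwise disjoint. Every other mode is an Ornstein--Uhlenbeck process.

\subsection{A Single Triad}

Let $z_j$ be the amplitude of the mode $na_j$. On $\cT_n$ the resonant system is
\begin{equation}\label{eq:triad}
 dz_j=\big(b_j\bar z_k\bar z_l-\nu n^2|a_j|^2z_j\big)dt+\sigma_{na_j}d\tilde W_{na_j},\qquad
 b_j=(a_1\times a_2)\big(|a_l|^{-2}-|a_k|^{-2}\big),
\end{equation}
where $(j,k,l)$ runs over the cyclic permutations of $(1,2,3)$. The $b_j$ are non-zero and their sum is zero. Hence the quadratic field $\cN$ in \eqref{eq:triad} preserves $|z|^2$ on $\mathbb{C}^3=\mathbb{R}^6$, and it is clearly divergence free. Let $\lambda^{(n)}(\nu)$ be the top Lyapunov exponent of \eqref{eq:triad}, and let $y$ denote a solution of its linearization.

\begin{Lem}\label{lem:triad}
For all $n$ and $\nu$ the process $(z,y/|y|)$ has a unique stationary measure. Moreover $\lambda^{(1)}(\nu)/\nu\to\infty$ as $\nu\to0$.
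\end{Lem}

\begin{proof}
Let $\mathfrak g$ be the real Lie algebra generated by the maps $D\cN(z)$, $z\in\mathbb{C}^3$. We claim that $\mathfrak gy=\mathbb{C}^3$ for every $y\ne0$. For $j\ne l$ and $w\in\mathbb{C}$ consider the maps
\[
 S^w_{jl}:(y_j,y_l)\mapsto(b_jw\bar y_l,\;b_lw\bar y_j),\qquad
 U^w_{jl}:(y_j,y_l)\mapsto(b_jwy_l,\;-b_l\bar wy_j),
\]
both of which send the remaining coordinate $y_k$ to zero. Then $S^w_{jl}=D\cN(\bar we_k)$, and a direct computation gives
\[
 [S^w_{jk},S^1_{kl}]=b_kU^w_{jl},\qquad
 [S^w_{jl},U^{w'}_{jl}]:(y_j,y_l)\mapsto2b_jb_l\big(-ww'\bar y_j,\;w\bar w'\bar y_l\big).
\]
Adding the last bracket for the pairs $(w,1)$ and $(iw,-i)$, we find that $\mathfrak g$ contains $y\mapsto w\bar y_je_j$ for every $w$. If $y_j\ne0$, these maps produce the whole $j$-th coordinate, and the maps $S^w_{jl}$ then produce the other two. This proves the claim.

The noise acts in all directions of $z$. The bracket of the drift of $(z,y/|y|)$ with a constant direction $e$ has two components. One depends only on $z$, and the other is the vector field induced by $D\cN(e)$ on the sphere. By the claim, the parabolic H\"ormander condition holds, uniformly for bounded viscosities.

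Next, the noise can steer $z$ along any smooth path. Holding $z$ at $Le$ for a time $t/L$, with $L\to\infty$, moves $y$ arbitrarily close to $e^{tD\cN(e)}y$. The group generated by these matrices has open orbits on the sphere, so it acts transitively. By the support theorem the process is irreducible, and by H\"ormander's theorem it is strong Feller. Since $|z|^2$ is a Lyapunov function, it has exactly one stationary measure.

Finally, $\nu^{1/2}z(\nu^{1/2}t)$ solves a system of the form in Proposition~\ref{prop:BBP} with $\epsilon=\nu^{3/2}$, and its exponent is $\nu^{1/2}\lambda^{(n)}(\nu)$. The last assertion follows.
\end{proof}

We define $\lambda_\triangle=\lambda^{(1)}$ and choose $\nu_0$ so that $\lambda_\triangle>0$ on $(0,\nu_0)$. From now on $\nu\in(0,\nu_0)$ is fixed.

\subsection{The Low Modes}

For a finite symmetric set $\cK\subset\Gamma\setminus\{0\}$ let $P_\cK$ be the projection onto the modes in $\cK$. If $v$ solves \eqref{eq:lin} and $v^h=(I-P_\cK)v$, then by \eqref{eq:B1}
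\begin{equation}\label{eq:high}
 \frac d{dt}\|v^h\|_{-4}^2\le-\nu\|v^h\|_{-3}^2+C_1R^2\|v\|_{-4}^2,
\end{equation}
with $C_1$ independent of $\cK$. We fix $N$ such that
\begin{equation}\label{eq:N}
 \nu N^2\ge C_0C_1+1.
\end{equation}
Let $\cK$ be the union of the ball $\{0<|k|\le N\}$, of $\cT_1$, and of every $\cT_n$ that meets this ball. On $P_\cK H^0$, whose norm we denote by $|\cdot|$, the resonant system is closed. We write it, together with its linearization, as
\begin{equation}\label{eq:lim}
 dz=(\cN(z)-\nu Az)\,dt+P_\cK\sigma\,d\tilde W,\qquad\dot y=(D\cN(z)-\nu A)y.
\end{equation}
Among the sets $\cT_n\subset\cK$, let $\cT_*$ be one with the largest exponent, and call this exponent $\lambda_*$. Then $\lambda_*\ge\lambda_\triangle(\nu)>0$. Since \eqref{eq:lim} is block diagonal and the Ornstein--Uhlenbeck blocks contract, $\lambda_*$ is the top exponent of \eqref{eq:lim}. We write $P_*$ for the projection onto the modes in $\cT_*$.

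\begin{Lem}\label{lem:unif}
For every $\varepsilon>0$ there is a $T_0$ such that every solution of \eqref{eq:lim} with deterministic data and $P_*y(0)\ne0$ satisfies
\begin{align*}
 \E\Big[\log\frac{|P_*y(T_0)|}{|P_*y(0)|}-|z(T_0)|^2+|z(0)|^2\Big]&\ge(\lambda_*-\varepsilon)T_0,\\
 \E\Big[\log\frac{|y(T_0)|}{|y(0)|}+|z(T_0)|^2-|z(0)|^2\Big]&\le(\lambda_*+\varepsilon)T_0.
\end{align*}
\end{Lem}

\begin{proof}
It\^o's formula gives $\E|z(t)|^2\le e^{-ct}|z(0)|^2+C$. Also $\frac d{dt}\log|y|=F(z,y/|y|)$, where $F$ is continuous and $|F|\le C(1+|z|)$, and the same holds for $P_*y$. So both logarithms have expected modulus at most $C(T_0+|z(0)|)$. Both inequalities follow when $|z(0)|^2\ge C'T_0$, provided that $C'$ is a large constant and $T_0$ is large.

Now take any sequence $T_0\to\infty$ and any data with $|z(0)|^2\le C'T_0$. The terms in $z$ cost at most $C$ in either inequality, so it is enough to consider the logarithms. The laws of $(z,y/|y|)$, averaged over $[0,T_0]$, have bounded second moments. Along a subsequence they converge to a stationary measure, and $T_0^{-1}\E\log(|y(T_0)|/|y(0)|)$ converges to the integral of $F$ against it. This integral is the mean growth rate of a tangent vector over the unique stationary law of $z$. It is therefore at most $\lambda_*$, which gives the second inequality.

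Apply the same argument to $(P_*z,P_*y/|P_*y|)$. By Lemma~\ref{lem:triad} the limit does not depend on the data. To identify it, take $P_*z$ stationary and $P_*y(0)$ independent and uniform on the sphere. Then $\E\log|P_*y(T_0)|$ differs by a bounded amount from the expected logarithm of the norm of the solution matrix. Hence the limit is $\lambda_*$, which gives the first inequality.
\end{proof}

\subsection{Growth of Aligned Vectors}

\begin{Def}
Let $\alpha\in(0,1)$. A non-zero $d\in H^0$ is \emph{$\alpha$-aligned} if $\|P_*d\|_{-4}\ge\alpha\|d\|_{-4}$.
\end{Def}

Under the full linearized equation, aligned vectors grow at the rate $\lambda_*$ for times of order $\log\beta$.

\begin{Prop}\label{prop:growth}
Fix $\alpha\in(0,1)$ and $M,D\ge1$. For every sufficiently large $\beta$ there is a deterministic $T\in[M\log\beta,2M\log\beta]$ such that every $\cF_0$-measurable, $\alpha$-aligned $d$ satisfies
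\[
 \Prb\big(\|J_{0,T}d\|_{-4}<\beta^{-1}e^{\lambda_*T}\|d\|_{-4}\big)\le(\log\beta)^{-D}.
\]
\end{Prop}

The proof is given in Section~\ref{sec:limit}. It is essential that $M$ is arbitrary, because the gain can then exceed any fixed power of $\beta$.

\section{Anti-Concentration of the Tangent Vector}\label{sec:anti}

In this section we show that an arbitrary vector grows as much as the aligned vectors do, up to a polynomial factor.

\subsection{Scattering by One Fourier Mode}

\begin{Lem}\label{lem:kick}
There is an $\alpha_*\in(0,1/2)$ with the following property. Let $\Lambda\ge1$, $\|v\|_0=1$ and $Q(v)\le\Lambda$. Then there are $p\in\Gamma$ with $0<|p|\le C\Lambda$ and $\zeta\in\{1,i\}$ such that $h=\zeta e^{ip\cdot x}+\bar\zeta e^{-ip\cdot x}$ and $f=2B(h,v)$ satisfy
\[
 \|P_*f\|_{-4}\ge2\alpha_*\|f\|_{-4},\qquad\|P_*f\|_{-4}\ge c\Lambda^{-2}.
\]
\end{Lem}

\begin{proof}
Choose $k$ that maximizes $|v_k|/|k|$, and call the maximum $V$. The modes with $|q|^2\le2\Lambda$ carry at least half of $\|v\|_0^2$, so $V\ge c/\Lambda$. Since $|v_k|\le1$, this gives $|k|\le C\Lambda$.

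A non-zero vector cannot be parallel or perpendicular to each of three pairwise non-parallel vectors. By compactness of the circle there is therefore an $a\in\cT_*$ with $|k\times a|\,|k\cdot a|\ge c|k|^2$. Changing the sign of $a$ if necessary, we may assume that $k\cdot a<0$. Put $p=a-k$. Then $|p|^2-|k|^2\ge2|k\cdot a|$ and $|k|\le|p|\le C|k|$, so
\[
 |b(p,k)|\ge\frac{|k\times a|\,|k\cdot a|}{|p|^2|k|^2}\ge\frac c{|k|^2}.
\]
We have $f_a=2\zeta b(p,k)v_k+\bar\zeta w$, where $w$ does not depend on $\zeta$. By the parallelogram law, one of the choices $\zeta\in\{1,i\}$ gives
\[
 |f_a|\ge2|b(p,k)v_k|\ge cV/|k|\ge c\Lambda^{-2}.
\]
On the other hand, \eqref{eq:b} and the choice of $k$ give $|f_q|\le4|q|^2V/|p|$ for every $q$. Hence $\|f\|_{-4}\le CV/|k|\le C|f_a|$.
\end{proof}

\subsection{Comparison With Perturbed Noises}

Set $\kappa=8s+28$, where $s$ is the exponent in \eqref{eq:noise}.

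\begin{Prop}\label{prop:anti}
Let $\beta$ be sufficiently large, $\Lambda\ge\beta$ and $\delta=\Lambda^{-9}$. Let $t_*\in[\delta,\Lambda]$, $G\ge1/\Lambda$ and $\pi_0\ge0$. Suppose that
\begin{equation}\label{eq:hyp}
 \Prb\big(\|J_{\delta,t_*}d\|_{-4}<G\|d\|_{-4}\big)\le\pi_0
\end{equation}
for every $\cF_\delta$-measurable, $\alpha_*$-aligned $d$. Then for every $\cF_0$-measurable, non-zero $v_0\in H^1$ and every integer $m\in[2,\Lambda]$,
\[
 \Prb\big(Q(v_0)\le\Lambda,\ \|J_{0,t_*}v_0\|_0<G\Lambda^{-\kappa}\|v_0\|_0\big)\le\frac3m+m^2\pi_0.
\]
\end{Prop}

\begin{proof}
Normalize $\|v_0\|_0=1$ and put $v(t)=J_{0,t}v_0$. We work on the event $\{Q(v_0)\le\Lambda\}\in\cF_0$; outside it the noise is left unperturbed. Choose $h$ and $f$ from Lemma~\ref{lem:kick}, measurably in $v_0$. Set
\[
 \gamma=\Lambda^{15},\qquad\eta=\Lambda^{-8s-10},\qquad\tau=\inf\{t:R(t)>\Lambda\}.
\]
By \eqref{eq:mom1}, $\Prb(\tau\le\Lambda)\le1/\Lambda$. Let $\Pi$ be the projection onto the modes with $\nu|k|^2\le\gamma$, and note that $\Pi h=h$. All pathwise estimates below are for times $t<\tau$.

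\emph{Step 1: the perturbed solutions.} For $j=1,\dots,m$ let $\rho^j$ solve
\[
 \partial_t\rho^j=-\nu A\rho^j+\beta\Theta\rho^j+B(2\omega+\rho^j,\rho^j)+g^j,\qquad
 g^j=\gamma\big(j\eta\,h\,\mathbf 1_{[0,1/\gamma]}(t)-\Pi\rho^j\big),
\]
with $\rho^j(0)=0$. Thus $g^j$ consists of a short pulse in the direction $h$ and a feedback which removes its effect. Let $\omega^j$ be the solution of \eqref{eq:abs} that starts from $\omega(0)$ and is driven by $\sigma\,dW+\mathbf 1_{t<\tau}\,g^jdt$. Then $\omega^j=\omega+\rho^j$ up to time $\tau$. Let $v^j$ solve the equation linearized along $\omega^j$, with $v^j(0)=v_0$.

The definition of $\Pi$ gives, for every $i$,
\begin{equation}\label{eq:FP}
 \tfrac\nu2\|\rho\|_{i+1}^2+\gamma\|\Pi\rho\|_i^2\ge\tfrac\gamma2\|\rho\|_i^2.
\end{equation}
By \eqref{eq:B1} and \eqref{eq:B3}, $|\langle B(2\omega+\rho^j,\rho^j),\rho^j\rangle|\le\frac\nu2\|\rho^j\|_1^2+C\Lambda^2\|\rho^j\|_0^2$. Since $C\Lambda^2\le\gamma/4$ and $j\le\Lambda$, the energy estimate yields
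\begin{equation}\label{eq:rho}
 \|\rho^j(t)\|_0\le C\Lambda\eta\,e^{-\gamma t/4}.
\end{equation}
On the range of $\Pi$ we have $\sigma_k^{-1}\le C\gamma^{s/2}$. Therefore
\[
 \int_0^\tau\|\sigma^{-1}g^j\|_0^2\,dt\le C\gamma^{s+1}\Lambda^2\eta^2=C\Lambda^{-s-3}.
\]
By Girsanov's theorem, the noise driving $\omega^j$ has the original law under an equivalent measure that agrees with $\Prb$ on $\cF_0$. The density $Z$ of this measure satisfies $\E(Z-1)^2\le C\Lambda^{-s-3}$. Put $v^0=v$ and
\[
 S_j=\{Q(v_0)\le\Lambda,\ \|v^j(t_*)\|_0<G\Lambda^{-\kappa}\},\qquad0\le j\le m.
\]
We conclude that
\begin{equation}\label{eq:TV}
 \Prb(S_0)\le\Prb(S_j)+1/\Lambda,\qquad1\le j\le m.
\end{equation}

\emph{Step 2: the shape of the perturbation.} Let $\varphi$ solve $\dot\varphi=\gamma(\mathbf 1_{[0,1/\gamma]}-\varphi)$ with $\varphi(0)=0$. Then $0\le\varphi\le Ce^{-\gamma t}$ and $\int_0^\delta\varphi\ge1/(2\gamma)$. The remainder $r^j=\rho^j-j\eta\varphi h$ satisfies
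\[
 \partial_tr^j+\nu Ar^j-\beta\Theta r^j+\gamma\Pi r^j=j\eta\varphi\,(\beta\Theta-\nu A)h+B(2\omega+\rho^j,\rho^j).
\]
By \eqref{eq:B1}, \eqref{eq:B2}, \eqref{eq:rho} and $\beta\le\Lambda$, the right side has $H^{-2}$ norm at most $C\Lambda^2\eta e^{-\gamma t/4}$. The energy estimate in $H^{-1}$, together with \eqref{eq:FP}, gives
\begin{equation}\label{eq:r}
 \|r^j(t)\|_{-1}\le C\Lambda^2\gamma^{-1/2}\eta\,e^{-\gamma t/4}\le\Lambda^{-3}\eta\,e^{-\gamma t/4}.
\end{equation}

\emph{Step 3: the differences are aligned.} Since $\|\rho^j\|_0$ is small, \eqref{eq:B1} and \eqref{eq:B3} give $\|v^j(t)\|_0\le e^{C\Lambda^2t}$. Duhamel's formula reads
\begin{equation}\label{eq:duh}
 v^j(t)-v(t)=\int_0^tJ_{t',t}\,2B(\rho^j,v^j)(t')\,dt'.
\end{equation}
For $t\le\delta$ the equation for $v^j$ shows that $\|\partial_tv^j\|_{-2}\le C\Lambda$. By interpolation,
\[
 \|v^j(t)-v_0\|_{-1}\le C(\Lambda\delta)^{1/2}=C\Lambda^{-4}.
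\]
Similarly, $\|f\|_{-3}\le C$ by \eqref{eq:B2}, so that $\|J_{t',t}f\|_{-3}\le C$ and $\|\partial_tJ_{t',t}f\|_{-5}\le C\Lambda$ for $t'\le t\le\delta$. Hence $\|J_{t',\delta}f-f\|_{-4}\le C\Lambda^{-4}$. We now insert
\[
 2B(\rho^j,v^j)=j\eta\varphi f+2j\eta\varphi\,B(h,v^j-v_0)+2B(r^j,v^j)
\]
into \eqref{eq:duh}. Using \eqref{eq:B2}, \eqref{eq:J} and \eqref{eq:r}, we obtain
\[
 \Big\|v^j(\delta)-v(\delta)-j\eta\Big(\int_0^\delta\varphi\Big)f\Big\|_{-4}\le C\eta\gamma^{-1}\Lambda^{-3}.
\]
By Lemma~\ref{lem:kick}, this error is at most $C\Lambda^{-1}\eta\gamma^{-1}\|P_*f\|_{-4}$. So for $i\ne j$, on $\{\tau>\delta\}$,
\begin{equation}\label{eq:dij}
 d^{ij}:=v^i(\delta)-v^j(\delta)\text{ is $\alpha_*$-aligned},\qquad
 \|d^{ij}\|_{-4}\ge c\eta\gamma^{-1}\Lambda^{-2}=c\Lambda^{1-\kappa}.
\end{equation}

\emph{Step 4: counting.} After time $\delta$ the perturbations are negligible. Indeed $\gamma\delta=\Lambda^6$, so on $\{\tau>\Lambda\}$ the estimates \eqref{eq:J} and \eqref{eq:rho} and the formula \eqref{eq:duh} give
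\begin{equation}\label{eq:neg}
 \|v^i(t_*)-v^j(t_*)-J_{\delta,t_*}d^{ij}\|_{-4}\le Ce^{C\Lambda^3-\Lambda^6/4}\le e^{-\Lambda}.
\end{equation}
The vectors $d^{ij}$ are $\cF_\delta$-measurable. We apply \eqref{eq:hyp} to each of them, after replacing it by a fixed aligned vector where $\tau\le\delta$ or $Q(v_0)>\Lambda$. Together with \eqref{eq:dij} and \eqref{eq:neg}, this shows that, outside an event of probability at most $1/\Lambda+m^2\pi_0$,
\[
 \|v^i(t_*)-v^j(t_*)\|_0\ge cG\Lambda^{1-\kappa}>2G\Lambda^{-\kappa}\qquad\text{for all }1\le i<j\le m.
\]
In that case at most one of the events $S_1,\dots,S_m$ occurs. Hence
\[
 \sum_{j=1}^m\Prb(S_j)\le1+m\big(1/\Lambda+m^2\pi_0\big).
\]
Averaging \eqref{eq:TV} over $j$ and using $m\le\Lambda$ completes the proof.
\end{proof}

\section{Positivity of the Lyapunov Exponent}\label{sec:pos}

Fix a non-zero $v_0\in H^1$ and write $v(t)=J_{0,t}v_0$, $Q(t)=Q(v(t))$ and $\ell=\log\beta$. We use Proposition~\ref{prop:anti} twice. Over short times it bounds the frequency of $v$, and over long times it gives growth.

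\subsection{Return From High Frequencies}

\begin{Lem}\label{lem:ret}
For all sufficiently large $\beta$,
\[
 \sup_{t\ge1}\E\,Q(t)^2\le C\ell^{10},\qquad\sup_{t\le1}\E\,Q(t)^2<\infty.
\]
Neither $C$ nor the threshold for $\beta$ depends on $v_0$.
\end{Lem}

\begin{proof}
We first show that, for all $t\ge0$ and $L\ge\ell^5$,
\begin{equation}\label{eq:step}
 \Prb\big(Q(t)\le L,\ Q(t+L^{-1/2})>L^{3/4}\big)\le CL^{-3}.
\end{equation}
Shift time so that $t=0$. Put $t_*=L^{-1/2}$, $\Lambda=\beta L^3$ and $m=\lfloor L^3\rfloor$. Let $\Omega'$ be the event that $R\le L^{1/10}$ on $[0,t_*]$. By \eqref{eq:mom1}, its complement has probability at most $L^{-9}$.

Let $d$ be $\alpha_*$-aligned. On $\Omega'$, the bounds \eqref{eq:B1} and \eqref{eq:J} and the skew-adjointness of $\Theta$ show that $\|P_*J_{\delta,t}d\|_{-4}$ changes at a rate at most $CL^{1/10}\|d\|_{-4}$. So \eqref{eq:hyp} holds with $G=\alpha_*/2$ and $\pi_0=L^{-9}$. By Proposition~\ref{prop:anti}, outside an event of probability $CL^{-3}$, the inequality $Q(0)\le L$ implies
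\[
 \log\frac{\|v(t_*)\|_0}{\|v(0)\|_0}\ge-C(\ell+\log L).
\]
On the other hand, suppose that $Q(t_*)>L^{3/4}$ and that $\Omega'$ occurs. The first inequality in \eqref{eq:Q} gives $Q\ge L^{3/4}/2$ on all of $[0,t_*]$. The second then shows that the same logarithm is at most $1-\nu L^{1/4}/4$. For $L\ge\ell^5$ and large $\beta$ the two bounds are incompatible. This proves \eqref{eq:step}.

Next fix $L\ge\ell^5$ and $t\ge2L^{-2/3}$. Define
\[
 L_i=L^{(4/3)^i},\qquad t_0=t,\qquad t_i=t_{i-1}-L_i^{-1/2}.
\]
All the $t_i$ are positive. Suppose that $Q(t)>L$. Since $Q$ is bounded on $[0,t]$, there is a first $i\ge1$ with $Q(t_i)\le L_i$, and then $Q(t_{i-1})>L_i^{3/4}$. By \eqref{eq:step},
\begin{equation}\label{eq:tail}
 \Prb(Q(t)>L)\le C\sum_{i\ge1}L_i^{-3}\le CL^{-3}.
\end{equation}
This gives the first assertion. If $t<2L^{-2/3}$ and $L\ge3Q(0)$, then by \eqref{eq:Q} the event $Q(t)>L$ forces $\sup_{[0,1]}R^2\ge cL^{2/3}$. So \eqref{eq:tail} holds in this case too, by \eqref{eq:mom1}, and the second assertion follows.
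\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Since (ii) implies (i), we prove (ii). As $\lambda<\lambda_*$, we may fix $M\ge1$ with
\[
 \lambda_*-\frac{\kappa+1}M>\lambda.
\]
Let $T$ be given by Proposition~\ref{prop:growth} with $\alpha=\alpha_*$ and $D=36$, and put $\Lambda=\beta$ and $t_*=\delta+T$. Then \eqref{eq:hyp} holds with $G=\beta^{-1}e^{\lambda_*T}$ and $\pi_0=\ell^{-36}$. For $t\ge1$ consider the increment
\[
 X=\log\|v(t+t_*)\|_0-\log\|v(t)\|_0.
\]
We apply Proposition~\ref{prop:anti} from time $t$, with $m=\lfloor\ell^{12}\rfloor$. By Lemma~\ref{lem:ret}, $\Prb(Q(t)>\beta)\le C\ell^{10}\beta^{-2}$. Hence
\[
 X\ge\lambda_*T-(\kappa+1)\ell\ge\Big(\lambda_*-\frac{\kappa+1}M\Big)T
\]
outside an event of probability at most $C\ell^{-12}$.

On the exceptional event we use \eqref{eq:Q}, which gives $X\ge-\int_t^{t+t_*}(2\nu Q+CR^2)$. By Lemma~\ref{lem:ret} and \eqref{eq:mom1}, this integral has $L^2(\Omega)$ norm at most $CT\ell^5$. The Cauchy--Schwarz inequality yields
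\[
 \E X\ge(1-C\ell^{-12})\Big(\lambda_*-\frac{\kappa+1}M\Big)T-CT\ell^{-1}\ge\lambda t_*
\]
for all $\beta\ge\beta_0$, where $\beta_0$ does not depend on $t$ or $v_0$.

We sum this inequality over consecutive intervals of length $t_*$, starting at time $1$. By \eqref{eq:Q} and Lemma~\ref{lem:ret}, the initial interval $[0,1]$ and the last incomplete interval contribute a bounded amount. This proves (ii). \qed

\section{Example: Barotropic Flow on a Resonant Torus}\label{sec:ex}

The momentum equation in the primitive equations of the ocean (see \cite[Section 6]{DGT}) contains the Coriolis term $f\,\mathbf k\times\mathbf v$. In the $\beta$-plane approximation, $f=f_0+\beta x_2$. Consider a layer of constant temperature and salinity, with a stress-free top and bottom, and let the forcing be independent of the depth. A depth-independent velocity $\mathbf v=u$ is then horizontally divergence free, and the vertical velocity vanishes. The curl of the Coriolis term is $\beta u_2$, so the curl of the momentum equation is \eqref{eq:main}. Theorem~\ref{thm:main} thus describes horizontally periodic barotropic flow at a large Reynolds number, in the regime of weakly interacting Rossby waves.

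It remains to produce simply resonant lattices. We identify $\mathbb{R}^2$ with $\mathbb{C}$, so that $\theta_k=\operatorname{Re}(1/k)$.

\begin{Prop}\label{prop:lat}
For almost every $w\in\mathbb{C}$, the lattice $e^{i\phi}(\mathbb{Z}+w\mathbb{Z})$ is simply resonant for a dense set of angles $\phi$. In particular, simply resonant lattices are dense among all lattices.
\end{Prop}

\begin{proof}
Regard the elements of $\mathbb{Z}+w\mathbb{Z}$ as affine functions of $w$. To a triad $a=\{a_1,a_2,a_3\}$ associate the rational function
\[
 g_a(w)=\frac1{a_1}+\frac1{a_2}+\frac1{a_3}.
\]
In homogeneous coordinates the $a_i$ are pairwise non-proportional linear forms, and $g_a$ has poles exactly along their three kernels. Hence $g_a$ is not identically zero, and $kg_a$ is not constant for any non-zero lattice vector $k$. If $g_{a'}/g_a$ is constant, then after relabeling $a_i'=r_ia_i$ with rational $r_i$. Since both triads sum to zero, the $r_i$ are equal.

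A non-constant rational function is real only on a null set. So for almost every $w$, simultaneously for all triads $a$, $a'$ and all non-zero lattice vectors $k$, we have:
\begin{itemize}
\item $g_a(w)\ne0$, and the vectors of $a$ have three different lengths;
\item $kg_a(w)$ is not real;
\item $g_{a'}(w)/g_a(w)$ is real only if $a'$ is a rational multiple of $a$.
\end{itemize}
Fix such a $w$, and a triad $a$ in which $a_1$ is a primitive lattice vector; for instance, $a=\{1,w,-1-w\}$. Any rational multiple of $a$ that lies in the lattice is then an integer multiple. Choose $\phi$ so that $e^{-i\phi}g_a(w)$ is purely imaginary.

The rotated triad $e^{i\phi}a'$ is resonant exactly when $g_{a'}(w)/g_a(w)$ is real. Likewise $\theta$ vanishes at $e^{i\phi}k$ exactly when $kg_a(w)$ is real. Thus the rotated lattice is simply resonant.

Finally, $g_a(w)\to1/a_1$ when $a_1$ is fixed and $|a_2|\to\infty$. The directions of primitive vectors are dense, so the admissible angles $\phi$ are dense. Definition~\ref{def:res} is invariant under dilations, which gives the last assertion.
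\end{proof}

\section{The Passage to the Limit}\label{sec:limit}

This section proves Proposition~\ref{prop:growth}. Put $\ell=\log\beta$ and $\varepsilon=1/(20M)$, and take $T_0$ from Lemma~\ref{lem:unif}. Let $t_j=jT_0$ and $I_j=[t_j,t_{j+1}]$, and let $T=t_{n_0}$ be the first $t_j$ that is at least $M\ell$. For large $\beta$ we have $T\le2M\ell$, so that
\begin{equation}\label{eq:eps}
 e^{2\varepsilon T}\le\beta^{1/5}.
\end{equation}
Constants may now depend on $\alpha$ and $M$. We write $\beta^{o(1)}$ for deterministic factors bounded by $\exp(C\ell^{3/4})$.

Normalize $\|d\|_{-4}=1$ and set
\[
 v(t)=J_{0,t}d,\qquad\tilde v(t)=e^{-\beta t\Theta}v(t),\qquad z=P_\cK\tilde\omega,\qquad y=P_\cK\tilde v.
\]
Since $d$ is aligned, $c\le|P_*y(0)|\le|y(0)|\le C$. Let $(z^j,y^j)$ be the solution of the resonant system \eqref{eq:lim} on $I_j$ with data $(z(t_j),y(t_j))$.

\subsection{The Good Event}

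Define
\begin{align*}
 \xi_j^-&=\log\frac{|P_*y^j(t_{j+1})|}{|P_*y(t_j)|}-|z^j(t_{j+1})|^2+|z(t_j)|^2,\\
 \xi_j^+&=\log\frac{|y^j(t_{j+1})|}{|y(t_j)|}+|z^j(t_{j+1})|^2-|z(t_j)|^2,
\end{align*}
with the convention that $\xi_j^\pm=\lambda_*T_0$ if $P_*y(t_j)=0$. By Lemma~\ref{lem:unif},
\[
 \E[\xi_j^-\mid\cF_{t_j}]\ge(\lambda_*-\varepsilon)T_0,\qquad
 \E[\xi_j^+\mid\cF_{t_j}]\le(\lambda_*+\varepsilon)T_0.
\]
Since $|\xi_j^\pm|\le C(1+\sup_{I_j}|z^j|^2)$, all moments of $\xi_j^\pm$ are bounded uniformly in $j$ and $\beta$. Consider the martingales with increments $\xi_j^\pm-\E[\xi_j^\pm\mid\cF_{t_j}]$. By Burkholder's inequality, their maxima over the first $n_0$ steps have $r$-th moments at most $C(r)\ell^{r/2}$.

We combine this with Lemma~\ref{lem:mom} and Chebyshev's inequality. For large $\beta$ we obtain an event of probability at least $1-\ell^{-D}$ on which
\begin{gather}
 \sup_{[0,T]}R\le\ell^{1/4},\qquad\max_{j<n_0}\|\tilde\omega\|_{C^{1/3}(I_j;H^{10})}\le\ell^{1/4},\label{eq:G1}\\
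 \int_{t'}^tR^2\le C_0(t-t')+\ell^{3/4}\qquad(0\le t'\le t\le T),\label{eq:G2}\\
 \sum_{j<n}\xi_j^-\ge(\lambda_*-\varepsilon)t_n-\ell^{3/4},\qquad
 \sum_{j<n}\xi_j^+\le(\lambda_*+\varepsilon)t_n+\ell^{3/4}\qquad(n\le n_0).\label{eq:G3}
\end{gather}
The rest of the argument is pathwise on this event.

\subsection{Averaging Over One Interval}

We claim that
\begin{equation}\label{eq:block}
 \sup_{I_j}|z-z^j|\le\beta^{-1/3+o(1)},\qquad
 \sup_{I_j}|y-y^j|\le\beta^{-1/3+o(1)}\|v(t_j)\|_{-4}.
\end{equation}
Fix $k\in\cK$. As $|p|\to\infty$, the frequency $\theta_p+\theta_{k-p}-\theta_k$ tends to $-\theta_k\ne0$. Since $\cK$ is finite, all the non-zero frequencies in the equations \eqref{eq:rot} with $k\in\cK$ have modulus at least $c$. For $|\vartheta|\ge1$ and $t\in I_j$, shifting the variable by $\pi/\vartheta$ gives the elementary bound
\begin{equation}\label{eq:osc}
 \Big|\int_{t_j}^te^{i\vartheta t'}F(t')\,dt'\Big|\le C|\vartheta|^{-1/3}\|F\|_{C^{1/3}(I_j)}.
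\end{equation}

By \eqref{eq:G1}, $\|\tilde\omega_p\|_{C^{1/3}(I_j)}\le\ell^{1/4}|p|^{-10}$. By \eqref{eq:J}, $\|v\|_{-4}\le\beta^{o(1)}\|v(t_j)\|_{-4}$ on $I_j$. The equation for $\tilde v$ contains $\beta$ only through unitary factors, so \eqref{eq:B1} gives $\|\partial_t\tilde v\|_{-6}\le CR\|v\|_{-4}$. Hence
\[
 \|\tilde v_q\|_{C^{1/3}(I_j)}\le\beta^{o(1)}|q|^6\|v(t_j)\|_{-4}.
\]
We apply \eqref{eq:osc} to each non-resonant term, with $F=\tilde\omega_p\tilde\omega_{k-p}$ or $F=\tilde\omega_p\tilde v_{k-p}$. The resulting series converge, because $|b(p,k-p)|\le C$ and $\sum_p|p|^{-10}|k-p|^6<\infty$.

Thus $z$ and $y$ satisfy the integrated form of \eqref{eq:lim} on $I_j$, with errors bounded by the right sides of \eqref{eq:block}. The noise cancels in $z-z^j$. As long as $|z-z^j|\le1$, the Lipschitz constants of the drifts are at most $C\ell^{1/4}$. Gronwall's inequality therefore loses only a factor $\beta^{o(1)}$, and \eqref{eq:block} follows.

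We also record that the logarithms of $|y^j|$ and $|P_*y^j|$ vary by at most $C\ell^{1/4}$ on $I_j$.

\subsection{The High Modes}

By \eqref{eq:high},
\[
 \frac d{dt}\|v^h\|_{-4}^2\le(C_1R^2-\nu N^2)\|v^h\|_{-4}^2+CR^2|y|^2.
\]
By \eqref{eq:N} and \eqref{eq:G2}, $\int_{t'}^t(C_1R^2-\nu N^2)\le-(t-t')+C_1\ell^{3/4}$. Since $\|v^h(0)\|_{-4}\le C|y(0)|$, Gronwall's inequality gives
\begin{equation}\label{eq:vh}
 \|v(t)\|_{-4}\le\beta^{o(1)}\sup_{[0,t]}|y|,\qquad t\le T.
\end{equation}

\subsection{Conclusion}

We show by induction on $n\le n_0$ that
\begin{equation}\label{eq:ind}
 0<\|v(t_n)\|_{-4}\le\beta^{1/4}|P_*y(t_n)|.
\end{equation}
This holds for $n=0$. Assume that it holds for all indices $j<n$. For these $j$, \eqref{eq:block} gives
\[
 \sup_{I_j}|y-y^j|\le\beta^{-1/12+o(1)}|P_*y(t_j)|.
\]
Consequently $\sup_{I_j}|y|\le\beta^{o(1)}|y(t_j)|$. Moreover, replacing $(z^j,y^j)$ by $(z,y)$ in $\xi_j^\pm$ changes it by at most $\beta^{-1/20}$. After this replacement the sums in \eqref{eq:G3} telescope. They have at most $C\ell$ terms, and $|z|^2\le C\ell^{1/2}$. We obtain, for all $j\le n$,
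\begin{equation}\label{eq:two}
 |P_*y(t_j)|\ge\beta^{-o(1)}e^{(\lambda_*-\varepsilon)t_j},\qquad
 |y(t_j)|\le\beta^{o(1)}e^{(\lambda_*+\varepsilon)t_j},
\end{equation}
with factors that do not depend on $n$. Now \eqref{eq:vh}, \eqref{eq:two} and \eqref{eq:eps} give
\[
 \|v(t_n)\|_{-4}\le\beta^{o(1)}e^{(\lambda_*+\varepsilon)t_n}\le\beta^{1/5+o(1)}|P_*y(t_n)|.
\]
For large $\beta$ this proves \eqref{eq:ind} at the index $n$ and closes the induction.

Finally, \eqref{eq:two} at $t_{n_0}=T$ yields
\[
 \|v(T)\|_{-4}\ge c|P_*y(T)|\ge\beta^{-1/10-o(1)}e^{\lambda_*T}\ge\beta^{-1}e^{\lambda_*T}.
\]
This proves Proposition~\ref{prop:growth}. \qed

\section{Appendix: Proof of the Moment Bounds}\label{sec:app}

We prove Lemma~\ref{lem:mom} by the usual argument for the Navier--Stokes equations \cite[Chapter 2]{KS}, checking that $\beta$ plays no role. By \eqref{eq:B1}, interpolation and Young's inequality, there is an integer $n$ such that
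\[
 |\langle B(\omega,\omega),A^{12}\omega\rangle|\le C\|\omega\|_{1/2}\|\omega\|_{12}\|\omega\|_{13}
 \le\tfrac\nu2\|\omega\|_{13}^2+C\big(1+\|\omega\|_0^{2n}\big).
\]
Let $\Phi=1+\|\omega\|_{12}^2+C'\|\omega\|_0^{2n}$ with $C'$ large. The operator $\Theta$ does not appear in It\^o's formula for $\Phi$, and $B$ does not appear in It\^o's formula for $\|\omega\|_0^{2n}$. Hence
\begin{equation}\label{eq:ito}
 d\Phi+c\,\Phi\,dt\le C\,dt+d\mathcal M,\qquad d\langle\mathcal M\rangle\le C\Phi^{2-1/n}dt,
\end{equation}
where $\mathcal M$ is a local martingale.

Solutions with data in $H^0$ belong to $H^{12}$ at positive times. Applying It\^o's formula to the powers of $\Phi$, we therefore find that all moments of $\Phi$ under the invariant measure are bounded uniformly in $\beta$. The Burkholder--Davis--Gundy inequality and stationarity then give, for $T\ge1$,
\[
 \E\sup_{[0,T]}\Phi^r\le C(r)T,\qquad\E\sup_{[0,T]}|\mathcal M|^r\le C(r)T^{r/2}.
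\]
This bounds the first term in \eqref{eq:mom1}. Integrating \eqref{eq:ito} over $[t',t]$ gives \eqref{eq:mom2}.

Lastly, the drift in \eqref{eq:rot} has $H^{10}$ norm at most $CR^2$, by \eqref{eq:B1}. The process $\sigma\tilde W$ is a Wiener process in $H^{10}$ whose law does not depend on $\beta$. This bounds the second term in \eqref{eq:mom1}. \qed

\end{document}
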